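\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\Dc}{\mathcal D}\newcommand{\Rc}{\mathcal R}\newcommand{\Bc}{\mathcal B}
\newcommand{\Hc}{\mathcal H}\newcommand{\Pc}{\mathcal P}\newcommand{\Ic}{\mathcal I}
\newcommand{\Id}{\mathrm{Id}}\newcommand{\tr}{\mathsf T}
\newcommand{\bE}{\mathbf E}\newcommand{\bH}{\mathbf H}\newcommand{\bD}{\mathbf D}\newcommand{\bB}{\mathbf B}
\newcommand{\nr}[1]{\left\Vert #1\right\Vert}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Price's law for Maxwell's equations]{Price's law and asymptotic profile for Maxwell's equations in asymptotically Euclidean media}
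\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the large time behavior, on compact sets, of electromagnetic waves in a smooth medium on $\R^3$ which tends to the vacuum like $|x|^{-\rho}$, for any $\rho>0$ and without any symmetry. We assume a weak form of local energy decay, which we prove for star-shaped media. The field is then $O(t^{-4-\rho})$. Its profile is a static field, and its amplitude is given explicitly by the values of the coefficients near the sphere of radius $t/2$. On a stationary spacetime with mass, without horizon or ergoregion, this gives Price's $t^{-5}$ law together with its coefficient. The bound previously known on general backgrounds was $t^{-4}$. The proof rests on a low frequency comparison with the vacuum resolvent.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Maxwell system
\begin{equation}\label{maxwell}
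\begin{cases}
M(x)\partial_tU=\Dc U,\quad \Div(MU)=0,&\text{on }\R\times\R^3,\\
U_{|t=0}=U_0,&\text{on }\R^3,
\end{cases}
\end{equation}
in a medium which is close to the vacuum far from the origin. Here $U=(\bE,\bH)$ and $MU=(\bD,\bB)$ take values in $\R^6$, and
\[
\Dc(\bE,\bH)=(\curl\bH,-\curl\bE),\qquad \Div(\bD,\bB)=(\dv\bD,\dv\bB).
\]
The $6\times6$ matrix $M(x)$ is smooth, real symmetric and positive definite. We set $V=M-\Id$ and $\jx=(1+|x|^2)^{1/2}$, and we assume that for some $\rho>0$
\begin{equation}\label{symbol}
|\partial^\alpha V(x)|\le C_\alpha\jx^{-\rho-|\alpha|},\qquad\alpha\in\N^3.
\end{equation}

This setting contains anisotropic dielectrics, for which $M=\mathrm{diag}(\varepsilon,\mu)$. It also contains Maxwell's equations for a stationary Lorentzian metric
\[
\mathsf g=-N^2\dd t^2+\gamma_{ij}(\mathrm dx^i+\beta^i\dd t)(\mathrm dx^j+\beta^j\dd t)
\]
on $\R\times\R^3$, as soon as $\partial_t$ is timelike, that is $|\beta|_\gamma<N$. In that case $M^{-1}$ is given by the constitutive relations (see \cite{Pl})
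\[
\bE=\frac{N}{\sqrt{\det\gamma}}\,\gamma\bD+\beta\times\bB,\qquad
\bH=\frac{N}{\sqrt{\det\gamma}}\,\gamma\bB-\beta\times\bD.
\]
The gravitational field of an isolated body of mass $m$ behaves at infinity like $-(1-2m/|x|)\dd t^2+(1+2m/|x|)\dd x^2$. It corresponds to
\begin{equation}\label{mass}
\Big|\partial^\alpha\Big(V(x)-\frac{2m}{|x|}\Id\Big)\Big|\le C_\alpha|x|^{-1-\delta_0-|\alpha|},\qquad |x|\ge1,
\end{equation}
for some $\delta_0>0$.

In the vacuum the strong Huygens principle holds, and a compactly supported field leaves any ball in finite time. A nontrivial $V$ scatters a part of the wave back towards the origin. Our aim is to compute this tail.

\medskip
The question goes back to Price \cite{Pr}. He predicted that on the Schwarzschild spacetime the $\ell$-th multipole decays locally like $t^{-2\ell-3}$. This means $t^{-3}$ for a scalar wave and $t^{-5}$ for an electromagnetic wave, which has no radiating monopole. In the physics literature such tails are derived formally from the first Born approximation, see \cite{CLSY,Po}.

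Scalar waves are now well understood. The bound $t^{-3}$ is proved on general backgrounds in \cite{Ta,MTT12}, under an assumption of local energy decay, and the leading term is computed in \cite{AAG,Hi}. Metrics with a decay rate $\rho>1$ are studied in \cite{Mo,MW}, and \cite{LO} develops a general approach to tails in odd space dimensions. For long range perturbations we refer to \cite{BH,BB}. In this last setting, Fahs and Royer \cite{FR} compare the resolvent with the free resolvent at low frequencies, and so gain almost a factor $t^{-\rho}$ in odd dimensions.

Less is known for Maxwell's equations. The sharp asymptotics are proved on the Schwarzschild and Kerr spacetimes \cite{MZ,Mi}. The proofs go through the scalar Teukolsky equation, which depends on the special algebraic structure of these metrics. On general backgrounds the best result that we know is due to Metcalfe, Tataru and Tohaneanu \cite{MTT17}. Assuming a weak local energy decay, they obtain $t^{-4}$ on compact sets, one power short of Price's law, for metrics which are spherically symmetric up to $O(|x|^{-2})$. Low frequency expansions of the resolvent are available for media which converge fast enough to the vacuum \cite{Pa}. We know of no sharp decay rate for a general medium satisfying \eqref{symbol}.

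\medskip
As in \cite{Ta,MTT17}, we exclude strong trapping by an assumption of local energy decay. We need only a weak form of it, with an arbitrarily small gain and an arbitrary loss of derivatives. We assume that there exist $\kappa\in]0,\frac12]$, $k\in\N$ and $C>0$ such that the solutions of \eqref{maxwell} with $U_0\in H^k$ satisfy
\begin{equation}\label{LED}
\int_0^T\nr{\jx^{-1}U(t)}_{L^2}^2\dd t\le C\,T^{1-2\kappa}\nr{U_0}_{H^k}^2,\qquad T\ge1.
\end{equation}

\begin{proposition}\label{prop:star}
Assume that the medium is star-shaped, in the sense that the matrix $M+x\cdot\nabla M$ is positive definite for every $x$. Then \eqref{LED} holds with $\kappa=\frac12$ and $k=0$.
\end{proposition}

The same condition is used for the time-harmonic problem in \cite{CMS}. A static spherically symmetric spacetime has $M=n(r)\Id$ in isotropic coordinates. The condition then reads $(rn)'>0$, which says that there is no circular light ray. It is stable under small perturbations of $M$ and $x\cdot\nabla M$, symmetric or not. So the theorems below apply unconditionally to such stars and to their slowly rotating or deformed versions.

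\medskip
Three objects enter the statement. We write $L^{2,\sigma}=L^2(\jx^{2\sigma}\dd x)$.

The first object is the profile. By Lemma \ref{lem:Phi} below, there is a unique $6\times6$ matrix function $\Phi$ such that
\begin{equation}\label{def:Phi}
\Dc\Phi=0,\qquad\Div(M\Phi)=0,\qquad\Phi-\Id\in L^{2,-\sigma}\text{ for some }\sigma<\tfrac32.
\end{equation}
Its columns are the static fields induced in the medium by uniform external fields.

The second is a moment of the data. Let $U_0\in C_0^\infty$ satisfy $\Div(MU_0)=0$. By the Poincar\'e lemma with compact supports, $MU_0=\Dc F$ for some $F\in C_0^\infty(\R^3;\R^6)$. We set
\begin{equation}\label{def:p}
p=\int_{\R^3}\Phi(x)^\tr M(x)F(x)\dd x\in\R^6.
\end{equation}
Two choices of $F$ differ by a pair of gradients of test functions, so they give the same $p$. In the vacuum, $p=\frac12\int(-x\times\bB_0,\,x\times\bD_0)\dd x$.

The third is the amplitude. For $\omega\in\mathbb S^2$ we define two symmetric matrices by
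\[
P_\omega(\bE,\bH)=\big((\omega\cdot\bE)\omega,(\omega\cdot\bH)\omega\big),\qquad
\Omega_\omega(\bE,\bH)=(\omega\times\bH,-\omega\times\bE),
\]
and we set
\[
\mathsf k(z,\omega)=(z^2+z+1)(\Id-P_\omega)-2(z+1)P_\omega-(z^2+z)\Omega_\omega.
\]
We define $V_0(r),\dots,V_4(r)$ by
\[
\sum_{j=0}^4z^jV_j(r)=\int_{\mathbb S^2}\mathsf k(z,-\omega)V(r\omega)\mathsf k(z,\omega)\dd\omega,
\]
and finally
\begin{equation}\label{def:B}
\Bc(t)=-\frac1{32\pi^2}\sum_{j=0}^42^{-j}\,\partial_r^j\big(r^{j-4}V_j(r)\big)\Big|_{r=t/2}.
\end{equation}
By \eqref{symbol} we have $\Bc^{(n)}(t)=O(t^{-4-\rho-n})$ for all $n\in\N$. Throughout the paper,
\[
a=\tfrac13\min(\rho,1).
\]
Here is our main result.

\begin{theorem}\label{th:main}
Assume \eqref{symbol} and \eqref{LED}. Let $U$ be the solution of \eqref{maxwell} with $U_0\in C_0^\infty$. For $R>0$ and $\vartheta\in]0,a[$ there exists $C>0$ such that, for $t\ge1$,
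\[
\sup_{|x|\le R}\big|U(t,x)-\Phi(x)\Bc(t)p\big|\le C\,t^{-4-\rho-\vartheta}.
\]
In particular $U(t,x)=O(t^{-4-\rho})$, uniformly on compact sets.
\end{theorem}

The amplitude $\Bc(t)$ is the echo sent back by the sphere of radius $t/2$. The rest of the medium enters the leading term only through the static fields. For a gravitational field we get Price's law.

\begin{theorem}\label{th:price}
Assume \eqref{mass} and \eqref{LED}, and let $0<\vartheta<\min(\delta_0,\frac13)$. For $U_0\in C_0^\infty$ we have, uniformly on compact sets,
\[
U(t,x)=-\frac{16\,m}{\pi\,t^5}\,\Phi(x)p+O(t^{-5-\vartheta}).
\]
\end{theorem}

Every $p\in\R^6$ is attained by some $U_0$, and $\Phi p$ does not vanish identically if $p\ne0$ (Lemma \ref{lem:Phi}). So when $m\ne0$ the rate is exactly $t^{-5}$, except for data in a subspace of codimension 6. The rate of Theorem \ref{th:main} is also optimal for every $\rho>0$. Indeed, if $V=v_0|x|^{-\rho}\Id$ for large $|x|$, then
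\begin{equation}\label{radial}
\Bc(t)=-\frac{v_0\,\rho(\rho+2)}{12\pi}\Big(\frac2t\Big)^{4+\rho}\Id
\end{equation}
for large $t$, and there are star-shaped media of this form with $v_0\neq0$.

Let us be clear about what is not proved. Unlike \cite{MTT17}, we do not allow horizons, ergoregions or time-dependent metrics, and we do not describe the field near null infinity. We verify \eqref{LED} only for star-shaped media. However, the same asymptotics hold after a suitable averaging in time for \emph{every} medium satisfying \eqref{symbol}, see Proposition \ref{prop:average}.

\medskip
Theorem \ref{th:main} follows from two estimates. The first shows that only frequencies of size about $1/t$ matter at time $t$. We say that $\theta\in C_0^\infty(]-1,1[)$ has order $n$ if $\int\theta=1$ and $\int t^j\theta(t)\dd t=0$ for $1\le j<n$. We write $\theta_\tau(t)=\tau^{-1}\theta(t/\tau)$, and $B(R)$ is the ball of radius $R$ centered at $0$.

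\begin{theorem}\label{th:high}
Assume \eqref{symbol} and \eqref{LED}, and set $\kappa_1=\kappa\min(\rho,1)$. Let $U_0\in C_0^\infty$, let $R>0$ and let $\theta$ have order $n\ge1$. There exists $C>0$ such that, for $1\le\tau\le t$,
\[
\nr{U(t)-(\theta_\tau*U)(t)}_{L^2(B(R))}\le C\,t^{\frac14}\Big(\frac\tau t+t^{-\kappa_1}\Big)^{\frac n2}.
\]
\end{theorem}

The second estimate concerns the normalized resolvent
\[
\Rc(s)=s(sM-\Dc)^{-1},\qquad\Re s>0.
\]
We fix $\chi\in C_0^\infty(B(2);[0,1])$ equal to 1 on $B(1)$. For $L\ge1$ we split
\[
V=V_L^{\rm in}+V_L^{\rm out},\qquad V_L^{\rm in}(x)=\chi(x/L)V(x).
\]
Let $\Bc_L$ be defined by \eqref{def:B} with $V_L^{\rm out}$ in place of $V$, and let $\widehat\Bc_L$ be its Laplace transform. We write $\langle\Phi,\varphi\rangle=\int\Phi^\tr\varphi\dd x$.

\begin{theorem}\label{th:low}
Assume \eqref{symbol} and let $R\ge1$. There exist $c,C>0$ with the following property. For each $L\ge R$ there is a holomorphic family of operators $A_L(s)$ on $L^2(B(R))$, defined for $|s|<c/L$ and of norm at most $C$, such that
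\[
\nr{\Rc(s)\varphi-A_L(s)\varphi-\Phi\widehat\Bc_L(s)\langle\Phi,\varphi\rangle}_{L^2(B(R))}
\le C\Big(\frac{|s|}{\Re s}\Big)^3L^{-3-\rho-a}\nr\varphi_{L^2}
\]
whenever $\Re s>0$, $|s|<c/L$ and $\varphi\in L^2$ is supported in $B(R)$.
\end{theorem}

The guiding idea of this theorem is that of \cite{FR}, which was used before for the Schr\"odinger equation in \cite{Ro}. One compares the resolvent with the free one, which produces no tail by the Huygens principle, and Hardy type inequalities turn the decay of the coefficients into smallness at low frequencies.

We change the implementation in two ways. First, we insert between the medium and the vacuum a medium truncated just below the wavelength. Its resolvent is holomorphic near $0$, so it absorbs all the regular terms at once. This gives the leading term, for every $\rho$. Second, $\Dc$ is not elliptic, and we do not use the Mourre theory to reach the continuous spectrum. Instead, Theorem \ref{th:high} lets us stay away from it. It is proved by commuting the equation with the scaling field, in the spirit of \cite{Ta,MTT17}.

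\subsection*{Plan of the paper}
Section \ref{sec:time} derives Theorems \ref{th:main} and \ref{th:price} from Theorems \ref{th:high} and \ref{th:low}. Section \ref{sec:low} reduces Theorem \ref{th:low} to an estimate for the truncated medium, which is established in Section \ref{sec:hardy}. Section \ref{sec:elliptic} collects the elliptic estimates, and Theorem \ref{th:high} is proved in Section \ref{sec:dilations}. The appendix contains the proof of Proposition \ref{prop:star}.

\section{From the resolvent to the large time profile}\label{sec:time}

From now on, $\nr\cdot$ is the norm of $L^2(\R^3)$ and $\nr\cdot_\sigma$ is the norm of $L^{2,\sigma}$. The operator $G=M^{-1}\Dc$, with domain $\{u\in L^2:\Dc u\in L^2\}$, is skew-adjoint on $\Hc=L^2(M\dd x)$. Its kernel consists of the curl-free fields, and the orthogonal complement of the kernel is
\[
\Hc_0=\{u\in\Hc:\Div(Mu)=0\}.
\]
The solution of \eqref{maxwell} is $U(t)=e^{tG}U_0$. Since the system is symmetric hyperbolic, it propagates at finite speed. From $\Rc(s)=s(s-G)^{-1}M^{-1}$ we get
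\begin{equation}\label{trivial}
\nr{\Rc(s)}_{\mathcal L(L^2)}\lesssim\Lambda,\qquad\Lambda:=\frac{|s|}{\Re s}\ge1.
\end{equation}
As $MU_0=\Dc F$, the Laplace transform of $U$ is
\begin{equation}\label{laplace}
\int_0^\infty e^{-st}U(t)\dd t=(sM-\Dc)^{-1}\Dc F=\Rc(s)MF-F.
\end{equation}
The factor $s$ in the definition of $\Rc(s)$ is thus provided by the constraint $\Div(MU_0)=0$.

We begin with the averaged asymptotics, for which \eqref{LED} is not needed.

\begin{proposition}\label{prop:average}
Assume \eqref{symbol} and let $\vartheta\in]0,a[$. There exist $\eta\in]0,\frac13[$ and $n_0\in\N$ such that, if $\theta$ has order $n\ge n_0$, $U_0\in C_0^\infty$ and $R>0$, then for $t$ large and $\tau=t^{1-\eta}$
\[
\nr{(\theta_\tau*U)(t)-\Phi\Bc(t)p}_{L^2(B(R))}\lesssim t^{-4-\rho-\vartheta}.
\]
\end{proposition}

\begin{proof}
We can assume that $R\ge1$ and that $\varphi=MF$ is supported in $B(R)$. Then $p=\langle\Phi,\varphi\rangle$. We set $L=t^{1-3\eta}$ and $\hat\theta(z)=\int e^{-zt'}\theta(t')\dd t'$. For a function $h$ of polynomial growth on the line $\Re s=1/t$, let
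\[
\Ic[h]=\frac1{2\pi i}\int_{\Re s=1/t}e^{st}\,\hat\theta(\tau s)\,h(s)\dd s.
\]
On this line $|\hat\theta(\tau s)|\le C_j(1+\tau|s|)^{-j}$ for every $j$. If $h$ is the Laplace transform of a bounded function $f$, then $\Ic[h]=(\theta_\tau*f)(t)$. If $h$ is a polynomial, then $\Ic[h]=(h(\partial_t)\theta_\tau)(t)=0$, because $t>\tau$.

Let $A_{L,J}$ be the Taylor polynomial of $A_L$ at $0$ of degree $J-1$, and set on $B(R)$
\[
h(s)=\Rc(s)\varphi-A_{L,J}(s)\varphi-\Phi\widehat\Bc_L(s)p.
\]
By \eqref{laplace},
\[
\Ic[h]=(\theta_\tau*U)(t)-\Phi\,(\theta_\tau*\Bc_L)(t)\,p.
\]
By \eqref{trivial} and the Cauchy inequalities, $\nr{h(s)}_{L^2(B(R))}$ is bounded on the line by a fixed power of $t+|s|$. For $|s|\ge t^{-1+2\eta}$ we have $\tau|s|\ge t^\eta$, so this part of the integral is $O(t^{-\infty})$.

On the remaining segment we have $|s|L\le t^{-\eta}$ and $\Lambda\le t^{2\eta}$. Theorem \ref{th:low} and the Cauchy inequalities give
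\[
\nr{h(s)}_{L^2(B(R))}\lesssim t^{-J\eta}+t^{6\eta}L^{-3-\rho-a}.
\]
The segment has length at most $2t^{-1+2\eta}$. We choose $\eta$ so small that $(17+3\rho+3a)\eta\le a-\vartheta$, and then $J$ large. We obtain
\[
\nr{\Ic[h]}_{L^2(B(R))}\lesssim t^{-4-\rho-\vartheta}.
\]

Finally, for $t$ large we have $\Bc_L=\Bc$ on $[t-\tau,t+\tau]$. By Taylor's formula,
\[
(\theta_\tau*\Bc_L)(t)=\Bc(t)+O(t^{-4-\rho-n\eta}),
\]
and it is enough to take $n_0\ge\vartheta/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We take $\eta$ as in Proposition \ref{prop:average}. For $n$ large and $\tau=t^{1-\eta}$, the bound of Theorem \ref{th:high} is $O(t^{-5-\rho})$. Hence $u(t)=U(t)-\Phi\Bc(t)p$ is $O(t^{-4-\rho-\vartheta})$ in $L^2(B(R))$, for every $R$.

We apply this result to the solutions $\partial_tU$ and $\partial_t^2U$. For them one can take $F$ equal to $U_0$ and $GU_0$ respectively. In both cases $MF\in\Dc C_0^\infty$, so $p=0$ because $\Dc\Phi=0$. Thus $\partial_tU$ and $\partial_t^2U$ are $O(t^{-4-\rho-\vartheta})$ in $L^2_{\rm loc}$.

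Since $\Dc u=M\partial_tU$ and $\Div(Mu)=0$, the elliptic estimate \eqref{interior}, applied to $\partial_tU$ and then to $u$, gives the same bound for $u$ in $H^2(B(R))$. We conclude by the Sobolev embedding.
\end{proof}

\begin{proof}[Proof of \eqref{radial} and of Theorem \ref{th:price}]
We have $\Omega_{-\omega}=-\Omega_\omega$, $\Omega_\omega^2=\Id-P_\omega$ and $\Omega_\omega P_\omega=P_\omega\Omega_\omega=0$. Therefore
\[
\mathsf k(z,-\omega)\mathsf k(z,\omega)=(2z^2+2z+1)(\Id-P_\omega)+4(z+1)^2P_\omega.
\]
The mean of $P_\omega$ on the sphere is $\frac13\Id$, so the mean of this product is $(2+4z+\frac83z^2)\Id$. If $V=v(r)\Id$ we get
\[
\Bc(t)=-\frac1{8\pi}\Big(2r^{-4}v+2(r^{-3}v)'+\frac23(r^{-2}v)''\Big)\Big|_{r=t/2}\Id.
\]
For $v=r^{-\rho}$ the bracket equals $\frac23\rho(\rho+2)r^{-4-\rho}$, which proves \eqref{radial}.

Under \eqref{mass} we have \eqref{symbol} with $\rho=1$. Since $\Bc$ is linear in $V$, it follows that $\Bc(t)=-\frac{16m}\pi t^{-5}\Id+O(t^{-5-\delta_0})$. We then apply Theorem \ref{th:main}.
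\end{proof}

\section{Comparison with the vacuum at low frequencies}\label{sec:low}

In this section we prove Theorem \ref{th:low}, assuming one estimate for the truncated medium.

Let $\Rc_0(s)=s(s-\Dc)^{-1}$. We have $\Dc^2=\Delta-\nabla\Div$ and $\Dc\nabla=0$, where $\nabla$ acts on pairs of functions. Therefore
\begin{equation}\label{R0}
\Rc_0(s)=(s^2+s\Dc-\nabla\Div)(s^2-\Delta)^{-1}.
\end{equation}
For $r=|x|>0$ and $\omega=x/r$, the Green function $g_s=e^{-sr}/(4\pi r)$ satisfies
\[
\nabla g_s=-\Big(s+\frac1r\Big)g_s\,\omega,\qquad
\nabla^2g_s=\Big[\Big(s^2+\frac{3s}r+\frac3{r^2}\Big)\omega\otimes\omega-\frac sr-\frac1{r^2}\Big]g_s.
\]
So, away from the diagonal, $\Rc_0(s)$ is the convolution by the symmetric matrix
\begin{equation}\label{kernel}
K(s,x)=\frac{e^{-sr}}{4\pi r^3}\,\mathsf k(sr,\omega).
\end{equation}
This is the field radiated by a point dipole. If $\Re s>0$ and $|s|\le1/L$, then
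\[
|K|+L|\nabla_xK|\lesssim e^{-r\Re s}\big(r^{-3}+|s|^2r^{-1}\big),\qquad r\ge L/2,
\]
and hence
\begin{equation}\label{kernel-L2}
\nr{K(s,\cdot)}_{L^2(|x|\ge L/2)}+L\nr{\nabla_xK(s,\cdot)}_{L^2(|x|\ge L/2)}\lesssim\Lambda L^{-\frac32}.
\end{equation}
Using polar coordinates and the change of variables $t=2r$, we also find
\begin{equation}\label{born}
\begin{aligned}
-\int K(s,-x)V_L^{\rm out}(x)K(s,x)\dd x
&=-\frac1{16\pi^2}\sum_{j=0}^4s^j\int_0^\infty e^{-2sr}r^{j-4}(V_L^{\rm out})_j(r)\dd r\\
&=\widehat\Bc_L(s).
\end{aligned}
\end{equation}

Let $M_L=\Id+V_L^{\rm in}$. At each point this is a convex combination of $\Id$ and $M$, so it is positive definite uniformly in $L$. We set $\Rc_L(s)=s(sM_L-\Dc)^{-1}$. Its transpose for the bilinear pairing $(u,v)=\int u\cdot v$ is $\Rc_L(s)^\tr=s(sM_L+\Dc)^{-1}$.

\begin{proposition}\label{prop:truncated}
Let $R\ge1$. There exist $c\in]0,1]$ and $C>0$ such that the following holds for all $L\ge R$.
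\begin{enumerate}[\rm(i)]
\item The operator $1_{B(R)}\Rc_L(s)1_{B(R)}$ has a holomorphic extension $A_L(s)$ to the disk $|s|<c/L$, of norm at most $C$.
\item If $\Re s>0$, $|s|<c/L$ and $\varphi$ is supported in $B(R)$, then
\[
\nr{\Rc_L(s)\varphi-K(s,\cdot)\langle\Phi,\varphi\rangle}_{L^2(|x|\ge L)}\le C\Lambda L^{-\frac32-a}\nr\varphi.
\]
The same estimate holds for $\Rc_L(s)^\tr$, with $K(s,-x)$ in place of $K(s,x)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:low}, assuming Proposition \ref{prop:truncated}]
Let $\varphi$ and $\psi$ be supported in $B(R)$ and have norm 1. We set $u=\Rc_L(s)\varphi$, $v=\Rc_L(s)^\tr\psi$ and $W=V_L^{\rm out}$. Two applications of the resolvent identity give
\[
(\Rc(s)\varphi,\psi)=(A_L(s)\varphi,\psi)-(Wu,v)+(\Rc(s)Wu,Wv).
\]
The matrix $W$ is supported in $\{|x|\ge L\}$ and bounded by $CL^{-\rho}$. By Proposition \ref{prop:truncated} and \eqref{kernel-L2}, the norms of $u$ and $v$ in $L^2(|x|\ge L)$ are $O(\Lambda L^{-3/2})$. With \eqref{trivial}, the last term is $O(\Lambda^3L^{-3-2\rho})$.

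In the middle term we replace $u$ and $v$ by the corresponding dipole fields. The error is $O(\Lambda^2L^{-3-\rho-a})$. By \eqref{born}, what remains is $\langle\Phi,\psi\rangle\cdot\widehat\Bc_L(s)\langle\Phi,\varphi\rangle$. Since $a\le\rho$, the theorem follows by duality.
\end{proof}

\section{Static fields and Hardy type inequalities}\label{sec:hardy}

We now prove Proposition \ref{prop:truncated}. Let $\Pi=-\nabla\Div(-\Delta)^{-1}$ be the orthogonal projection of $L^2$ onto curl-free fields. We use two classical facts.
\begin{enumerate}[(a)]
\item The singular integral operator $\Pi$ is bounded on $L^{2,\sigma}$ for $|\sigma|<\frac32$, see \cite{St}.
\item For $1\le\sigma<\frac32$, the convolution by $|x|^{-2}$ is bounded from $L^{2,\sigma}$ to $L^{2,\sigma-1}$. This follows from the Stein--Weiss form of Hardy's inequality \cite{SW},
\[
\nr{|x|^{\sigma'-1}(|x|^{-2}*f)}\lesssim\nr{|x|^{\sigma'}f},\qquad-\tfrac12<\sigma'<\tfrac32,
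\]
applied with $\sigma'=1$ and $\sigma'=\sigma$.
\end{enumerate}

We allow $L=\infty$, with $V_\infty^{\rm in}=V$ and $M_\infty=M$. The operator $\Pi M_L\Pi$ is coercive on the range of $\Pi$, uniformly in $L$. So we can define
\[
\Pi_L=\Pi(\Pi M_L\Pi)^{-1}\Pi.
\]
This operator is symmetric and uniformly bounded on $L^2$. The field $u=\Pi_L\varphi$ is the curl-free solution of $\Div(M_Lu)=\Div\varphi$. In particular $u=\Pi(\varphi-V_L^{\rm in}u)$, which gives, together with the transposed identity,
\begin{equation}\label{static}
\Pi_L=\Pi-\Pi V_L^{\rm in}\Pi_L=\Pi-\Pi_LV_L^{\rm in}\Pi.
\end{equation}

\begin{lemma}\label{lem:static}
Let $|\sigma|<\frac32$. Then $\Pi_L$ is bounded on $L^{2,\sigma}$, uniformly in $L\in[1,\infty]$. Moreover $1+V_L^{\rm in}\Pi$ is invertible on this space, with inverse $1-V_L^{\rm in}\Pi_L$.
\end{lemma}

\begin{proof}
By duality we can assume that $\sigma\ge0$. For $0\le\sigma'\le\sigma$, the first identity in \eqref{static} and (a) give
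\[
\nr{\Pi_L\varphi}_{\sigma'}\lesssim\nr\varphi_\sigma+\nr{\Pi_L\varphi}_{\sigma'-\rho}.
\]
Starting from the $L^2$ bound, we reach $\sigma'=\sigma$ in finitely many steps. The formula for the inverse follows from \eqref{static}.
\end{proof}

For the rest of this section we fix $\sigma=\frac32-a$. Since $\rho\ge3a$, we have
\begin{equation}\label{weights}
1<\sigma<\tfrac32,\qquad\sigma+\rho\ge\tfrac32+2a.
\end{equation}

\begin{lemma}\label{lem:Phi}
The function $\Phi=\Id-\Pi_\infty V$ is the unique solution of \eqref{def:Phi}. For compactly supported $\varphi\in L^2$ we have
\begin{equation}\label{moment}
\langle\Phi,\varphi\rangle=\int(\varphi-V\Pi_\infty\varphi)\dd x.
\end{equation}
If $\xi\in\R^6\setminus\{0\}$ then $\Phi\xi\not\equiv0$, and the map $U_0\mapsto p$ is onto $\R^6$.
\end{lemma}

\begin{proof}
By \eqref{weights} the columns of $V$ belong to $L^{2,-\sigma}$, so $\Phi$ is well defined and $\Phi-\Id\in L^{2,-\sigma}$. The relations $\Dc\Pi_\infty=0$ and $\Div M\Pi_\infty=\Div$ extend to this space by density. They give \eqref{def:Phi}. The symmetry of $\Pi_\infty$ gives \eqref{moment}.

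For uniqueness, let $w\in L^{2,-\sigma'}$ with $0\le\sigma'<\frac32$ satisfy $\Dc w=0$ and $\Div(Mw)=0$. Then $w+\Pi Vw$ is curl-free and divergence-free, hence harmonic. The space $L^{2,-\sigma'}$ contains no nonzero polynomial, so $w=-\Pi Vw$. Iterating as in Lemma \ref{lem:static}, we find $w\in L^2$. Then $w$ is curl-free and $\Pi Mw=0$, so $w=0$.

Finally, if $\xi\neq0$ then $\xi\notin L^{2,-\sigma}$, so $\Phi\xi\not\equiv0$. Thus no nonzero vector is orthogonal to all the values of \eqref{def:p} when $F$ runs over $C_0^\infty$. Each such $F$ defines an admissible datum $U_0=M^{-1}\Dc F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:truncated}]
We can assume that $\nr\varphi=1$. All the constants below are independent of $L$ and $s$.

\smallskip\noindent$\bullet$ The function $g_s-g_0$ is locally Lipschitz, and its second derivatives are locally integrable functions. So \eqref{R0} gives
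\[
\Rc_0(s)=\Pi+\Theta(s),
\]
where $\Theta(s)$ is the convolution by the locally integrable function $K(s,x)-K(0,x)$. This kernel is entire in $s$. It is bounded by $C|s||x|^{-2}$ when $|s|\le1/L$ and $|x|\le4L$. Let $X_L$ be the subspace of $L^{2,\sigma}$ of functions supported in $B(2L)$. By (b), for $q\in X_L$, $|s|\le1/L$ and $b\in[0,1]$,
\begin{equation}\label{Theta}
\nr{1_{B(2L)}\Theta(s)q}_{\sigma-b}\lesssim|s|L^{1-b}\nr q_\sigma.
\end{equation}

The operators $1+V_L^{\rm in}\Pi$ and $1-V_L^{\rm in}\Pi_L$ preserve $X_L$. By Lemma \ref{lem:static} and \eqref{Theta} with $b=0$, there exists $c\in]0,1]$ such that $1+V_L^{\rm in}(\Pi+\Theta(s))$ is invertible on $X_L$ for $|s|<c/L$. The inverse is holomorphic and uniformly bounded. Let $q=q(s)\in X_L$ be the solution of
\begin{equation}\label{LS}
q+V_L^{\rm in}(\Pi+\Theta(s))q=\varphi.
\end{equation}
For $\Re s>0$, the function $\Rc_0(s)q$ solves $(sM_L-\Dc)\Rc_0(s)q=s\varphi$, so
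\[
\Rc_L(s)\varphi=\Rc_0(s)q(s).
\]
This proves (i), with $A_L(s)\varphi=1_{B(R)}(\Pi+\Theta(s))q(s)$.

\smallskip\noindent$\bullet$ We show that $q$ is well localized, and we compute its integral. By \eqref{LS}, \eqref{Theta} and \eqref{weights},
\begin{equation}\label{q-local}
\nr q_{\frac32+2a}\lesssim1.
\end{equation}
Next we rewrite \eqref{LS} as
\[
(1+V\Pi)q=\varphi+h,\qquad h=V_L^{\rm out}\Pi q-V_L^{\rm in}\Theta(s)q.
\]
Since $\frac32+a-\rho\le\sigma-a$, we get from (a) and \eqref{Theta} with $b=a$
\[
\nr h_{\frac32+a}\lesssim\nr{1_{|x|\ge L}\Pi q}_{\sigma-a}+\nr{1_{B(2L)}\Theta(s)q}_{\sigma-a}\lesssim L^{-a}.
\]
By Lemma \ref{lem:static} we have $q=(1-V\Pi_\infty)(\varphi+h)$. By \eqref{weights}, the operator $1-V\Pi_\infty$ is bounded on $L^{2,3/2+a}$, and this space embeds in $L^1$. With \eqref{moment} we obtain
\begin{equation}\label{q-moment}
\Big|\int q\dd x-\langle\Phi,\varphi\rangle\Big|\lesssim L^{-a}.
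\end{equation}

\smallskip\noindent$\bullet$ Let $\Re s>0$. We write $q=q_1+q_2$ with $q_1=1_{B(L/2)}q$. By \eqref{q-local},
\[
\nr{q_2}\lesssim L^{-\frac32-a},\qquad\nr{q_2}_{L^1}\lesssim L^{-a},\qquad\int|y||q_1(y)|\dd y\lesssim L^{1-a}.
\]
The first bound and \eqref{trivial}, applied in the vacuum, give $\nr{\Rc_0(s)q_2}\lesssim\Lambda L^{-3/2-a}$. For $|y|\le L/2$, we have by \eqref{kernel-L2}
\[
\nr{K(s,\cdot-y)-K(s,\cdot)}_{L^2(|x|\ge L)}\lesssim|y|\Lambda L^{-\frac52}.
\]
Therefore
\[
\nr{\Rc_0(s)q_1-K(s,\cdot)\int q_1}_{L^2(|x|\ge L)}\lesssim\Lambda L^{-\frac32-a}.
\]
By \eqref{q-moment} and the $L^1$ bound on $q_2$, we have $\int q_1=\langle\Phi,\varphi\rangle+O(L^{-a})$. With \eqref{kernel-L2}, this proves (ii) for $\Rc_L(s)$.

For the transpose we replace $\Dc$ by $-\Dc$. This changes $K(s,x)$ into $K(s,-x)$ and leaves $\Pi$, $\Pi_L$ and $\Phi$ unchanged, so the same proof applies.
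\end{proof}

\section{Elliptic regularity}\label{sec:elliptic}

The operator $\Dc$ is not elliptic, but the overdetermined system $u\mapsto(\Dc u,\Div(Mu))$ is. Indeed, suppose that its symbol at $\xi\neq0$ vanishes on a vector $u$. The first equation gives $u=(\lambda_1\xi,\lambda_2\xi)$, and then the second gives $Mu\cdot\bar u=0$, so $u=0$. Hence, for bounded open sets $\mathcal O'\Subset\mathcal O$ and $j\in\N$,
\begin{equation}\label{interior}
\nr u_{H^{j+1}(\mathcal O')}\lesssim\nr{\Dc u}_{H^j(\mathcal O)}+\nr u_{L^2(\mathcal O)}\qquad\text{if }\Div(Mu)=0.
\end{equation}
The constant depends only on the two sets, on the lower bound of $M$ and on finitely many derivatives of $M$.

\begin{lemma}\label{lem:elliptic}
Let $j\in\N$ and $u\in\Hc_0\cap\mathrm{Dom}(G^j)$. Then
\begin{equation}\label{ell1}
\nr u_{H^j}\lesssim\sum_{i\le j}\nr{G^iu}\lesssim\nr{(1-G)^ju},
\end{equation}
and
\begin{equation}\label{ell2}
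\sum_{|\alpha|\le j}\nr{\jx^{|\alpha|}\partial^\alpha u}\lesssim\sum_{i\le j}\nr{\jx^iG^iu}.
\end{equation}
\end{lemma}

\begin{proof}
All the fields $G^iu$ satisfy the constraint, so we can iterate \eqref{interior}. This gives
\[
\nr u_{H^j(\mathcal O')}\lesssim\sum_{i\le j}\nr{G^iu}_{L^2(\mathcal O)}.
\]
Summing the squares over a covering by unit balls gives the first inequality in \eqref{ell1}. The second follows from the spectral theorem.

By \eqref{symbol}, the matrices $M(\lambda\,\cdot)$, $\lambda\ge1$, are uniformly smooth on any fixed annulus. After rescaling we get
\[
\sum_{|\alpha|\le j}\lambda^{|\alpha|}\nr{\partial^\alpha u}_{L^2(\lambda\le|x|\le2\lambda)}
\lesssim\sum_{i\le j}\lambda^i\nr{G^iu}_{L^2(\lambda/2\le|x|\le4\lambda)}.
\]
We sum the squares over dyadic $\lambda$ and add the estimate on the unit ball to obtain \eqref{ell2}.
\end{proof}

\section{Commutators with the generator of dilations}\label{sec:dilations}

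In this section we prove Theorem \ref{th:high}. We set $\delta=\min(\rho,1)$, so that $\kappa_1=\kappa\delta$. We denote by $\nr\cdot_{[T]}$ the norm of $L^2([0,T]\times\R^3)$. From \eqref{LED}, the conservation of energy, H\"older's inequality and \eqref{ell1}, we get for $u_0\in\Hc_0\cap\mathrm{Dom}(G^k)$ and $T\ge1$
\begin{equation}\label{LED2}
\nr{\jx^{-\delta}e^{tG}u_0}_{[T]}\lesssim T^{\frac12-\kappa_1}\nr{(1-G)^ku_0}.
\end{equation}

Commuting \eqref{maxwell} with the scaling field produces a source term of a special form, namely a polarization. We first extend \eqref{LED2} to such sources.

\begin{lemma}\label{lem:source}
Let $u$ and $Y$ be smooth on $[0,T]\times\R^3$ and compactly supported in $x$. Assume that
\[
\partial_t(Mu+Y)=\Dc u,\qquad\Div(Mu+Y)=0.
\]
Then, uniformly in $T\ge1$,
\[
\nr{\jx^{-\delta}u}_{[T]}\lesssim T^{\frac12-\kappa_1}\sum_{i\le k}\Big(\nr{\partial_t^iu(0)}+T^{\frac12}\nr{\partial_t^{i+1}Y}_{[T]}\Big)+\sum_{i\le k}\nr{\partial_t^iY}_{[T]}.
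\]
\end{lemma}

\begin{proof}
Let $\Pc$ be the orthogonal projection of $\Hc$ onto $\Hc_0$. The constraint gives $(1-\Pc)u=-(1-\Pc)M^{-1}Y$, and this part is bounded by $\nr Y_{[T]}$.

The other part $v=\Pc u$ solves $\partial_tv=Gv+f$, with $f=-\Pc M^{-1}\partial_tY$. Hence $(1-G)v=(1-\partial_t)v+f$, and by iteration
\[
v=(1-G)^{-k}(1-\partial_t)^kv+\sum_{i<k}(1-G)^{-i-1}(1-\partial_t)^if.
\]
The last sum is bounded by $\sum_{i\le k}\nr{\partial_t^iY}_{[T]}$. The first term solves the same equation as $v$, with source $(1-G)^{-k}(1-\partial_t)^kf$. We estimate it by Duhamel's formula, Minkowski's inequality and \eqref{LED2}. The $L^1$ norm in time of the source is bounded by $T^{1/2}$ times its $L^2$ norm, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:high}]
$\bullet$ Let $\mathbf d$ be the Dirac mass at $0$. The moments of $\mathbf d-\theta$ vanish up to order $n-1$. So $\mathbf d-\theta=\zeta^{(n)}$ for a bounded function $\zeta$ supported in $[-1,1]$, and the derivatives of $\zeta$ up to order $n$ are finite measures. We set $\zeta_\tau(t)=\tau^{-1}\zeta(t/\tau)$ and $w=\zeta_\tau*U$. Then $w$ is a smooth solution of the Maxwell system, and
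\begin{equation}\label{w}
\tau^n\partial_t^nw=U-\theta_\tau*U.
\end{equation}
All the time derivatives of $U$ are bounded in $L^2$, so
\[
\nr{\partial_t^{j+l}w(t)}\lesssim\tau^{-j}\qquad\text{for }0\le j\le n\text{ and }l\in\N.
\]
By finite speed of propagation, $w(0)$ and its time derivatives are supported in $B(C\tau)$. With \eqref{ell2}, this gives
\begin{equation}\label{data}
\nr{(x\cdot\nabla)^\nu\partial_t^{j+l}w(0)}\lesssim\tau^{-j}\qquad\text{for }\nu+j\le n\text{ and }l\in\N.
\end{equation}

\smallskip\noindent$\bullet$ Let $S=t\partial_t+x\cdot\nabla$ and $Q=1+T^{1-\kappa_1}/\tau$. We prove by induction on $\nu$ that
\begin{equation}\label{induction}
\nr{\jx^{-\delta}S^\nu\partial_t^{j+l}w}_{[T]}\lesssim T^{\frac12-\kappa_1}\tau^{-j}Q^\nu\qquad\text{for }\nu+j\le n\text{ and }l\in\N.
\end{equation}
For any derivative $\partial$ in $t$ or $x$ we have $\partial S=(S+1)\partial$. We apply $(S+1)^\nu$ to the two equations satisfied by $\partial_t^{j+l}w$. This shows that $u=S^\nu\partial_t^{j+l}w$ satisfies the assumptions of Lemma \ref{lem:source} with
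\[
Y=\sum_{\mu=1}^\nu\binom\nu\mu\big((x\cdot\nabla)^\mu M\big)\,S^{\nu-\mu}\partial_t^{j+l}w.
\]
At $t=0$ the operator $S$ acts as $x\cdot\nabla$. So \eqref{data} gives $\nr{\partial_t^iu(0)}\lesssim\tau^{-j}$ for every $i$. If $\nu=0$, then $Y=0$ and \eqref{induction} follows.

Now let $\nu\ge1$. By \eqref{symbol} we have $|(x\cdot\nabla)^\mu M|\lesssim\jx^{-\delta}$ for $\mu\geq1$. We use the induction assumption with $j$ to estimate $Y$, and with $j+1$ to estimate its time derivatives. The latter is allowed since $(\nu-1)+(j+1)\le n$. We obtain
\[
\nr Y_{[T]}\lesssim T^{\frac12-\kappa_1}\tau^{-j}Q^{\nu-1},\qquad
\nr{\partial_t^{i+1}Y}_{[T]}\lesssim T^{\frac12-\kappa_1}\tau^{-j-1}Q^{\nu-1},\quad i\in\N.
\]
Lemma \ref{lem:source} then bounds the left-hand side of \eqref{induction} by
\[
CT^{\frac12-\kappa_1}\tau^{-j}\Big(1+\frac{T^{1-\kappa_1}}\tau Q^{\nu-1}+Q^{\nu-1}\Big).
\]
This proves \eqref{induction}.

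\smallskip\noindent$\bullet$ Let $\chi_R=\chi(\cdot/R)$. The operators $S$ and $x\cdot\nabla$ commute, and
\[
t^n\partial_t^n=\prod_{i=0}^{n-1}(S-x\cdot\nabla-i).
\]
So \eqref{induction} with $j=0$ gives, for $l\in\{0,1\}$,
\[
\nr{\chi_R\,t^n\partial_t^{n+l}w}_{L^2([0,T];H^{-n})}\lesssim T^{\frac12}Q^n.
\]
We now fix $t\ge\tau$, take $T=2t$ and use the Sobolev embedding on $[t,t+1]$. By \eqref{w},
\[
\nr{\chi_R(U-\theta_\tau*U)(t)}_{H^{-n}}\lesssim t^{\frac12}\Big(\frac{\tau Q}t\Big)^n\lesssim t^{\frac12}\Big(\frac\tau t+t^{-\kappa_1}\Big)^n.
\]
On the other hand, the same function is bounded in $H^n$ by \eqref{ell1}. The inequality $\nr f^2\le\nr f_{H^{-n}}\nr f_{H^n}$ completes the proof.
\end{proof}

\appendix
\section{Star-shaped media}

We prove Proposition \ref{prop:star} with a multiplier of Morawetz type \cite{Mor}.

\begin{proof}[Proof of Proposition \ref{prop:star}]
By density we can take $U_0\in\Hc_0\cap\mathrm{Dom}(G)$. Then $U(t)\in H^1$ by \eqref{ell1}. Let $e=\frac12MU\cdot U$. From \eqref{maxwell} we get, with summation over repeated indices,
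\[
\partial_t(\bD\times\bB)_i=\partial_j(\bD_j\bE_i+\bB_j\bH_i)-\partial_ie+\tfrac12(\partial_iM)U\cdot U.
\]
Let $\epsilon=\frac12\min(\rho,1)$ and $\ell\ge1$. With $r=|x|$, we set
\[
h(r)=\big(1+(r/\ell)^\epsilon\big)^{-1/\epsilon},\qquad
\varpi(r)=-\frac{rh'(r)}{h(r)}=\frac{(r/\ell)^\epsilon}{1+(r/\ell)^\epsilon}.
\]
The vector field $h(r)x$ is bounded and Lipschitz. Denoting radial components by a subscript $r$, we find after an integration by parts
\begin{equation}\label{morawetz}
\frac{\mathrm d}{\mathrm dt}\int h\,x\cdot(\bD\times\bB)\dd x=\frac12\int h\,\mathcal J\dd x,
\end{equation}
where
\[
\mathcal J=(M+x\cdot\nabla M)U\cdot U-\varpi\big(MU\cdot U-2\bD_r\bE_r-2\bB_r\bH_r\big).
\]

By \eqref{symbol} we have, uniformly in $\ell$,
\[
\mathcal J\ge(1-\varpi)|U|^2+2\varpi(\bE_r^2+\bH_r^2)-C\jx^{-\rho}|U|^2.
\]
Moreover $1-\varpi\ge(1+r^\epsilon)^{-1}$ and $\epsilon<\rho$. So there exists $R_0$, independent of $\ell$, such that $\mathcal J\ge\frac12(1-\varpi)|U|^2$ for $r\ge R_0$.

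On $B(R_0)$, the function $\varpi$ tends uniformly to $0$ as $\ell\to\infty$. Since the medium is star-shaped, we can fix $\ell$ so large that $\mathcal J\gtrsim|U|^2$ on this ball. Altogether,
\[
h\mathcal J\gtrsim\jx^{-1-\epsilon}|U|^2\ge\jx^{-2}|U|^2.
\]
The integral on the left of \eqref{morawetz} is bounded by a multiple of the conserved energy. Integrating in time, we obtain
\[
\int_0^\infty\nr{\jx^{-1}U(t)}^2\dd t\lesssim\nr{U_0}^2.\qedhere
\]
\end{proof}

\end{document}
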